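# The scaling limit of interacting spanning trees in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We weight the spanning trees of $\mathbb Z^3$ by an arbitrary finite-range interaction, of any strength, and prove that the scaling limit is a linear image of that of the uniform spanning tree. For weak symmetric interactions no linear map is needed.

## 1. Introduction

The uniform spanning tree (UST) of $\mathbb Z^3$ is a single tree with one end [P]. Every vertex $x$ is therefore joined to infinity by a unique path, its *branch*, and the branch is distributed as a loop-erased random walk (LERW).

Kozma [K] proved that three-dimensional LERW has a scaling limit, invariant under dilations and rotations. The limit is a simple curve [SS] whose dimension $\beta\in(1,5/3]$ is the growth exponent of the walk [Sh]. Convergence also holds in the natural parametrization [LS], and for the whole tree [ACHS]. Recently Cai, Li and Shiraishi [CLS], following Cai [C], characterized the limit in terms of Brownian motion and deduced its invariance under inversion.

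Kozma proposed his methods as a step towards universality. The word has two meanings. In the narrower one, the lattice is replaced by another graph. Such a result is known in the plane [LSW, YY], and work on the three-dimensional case is announced in [CLS, Remark 1.6]. Here the model remains exactly solvable: it is still generated by a random walk, and its edges still form a determinantal process.

In statistical mechanics universality means more, namely that the limit survives a change of the Hamiltonian. One might reward the tree for every leaf, or charge it for every turn. Wilson's algorithm and the determinantal formulas then no longer apply. Theorems of this kind are known for correlation functions of planar dimer and Ising models [GMT, AGG], by renormalization group methods that need a small coupling constant. I know of none for the scaling limit of a spanning tree. In this paper we prove one in three dimensions, with no restriction on the coupling.

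An *interaction* is a finite set $F$ of edges of $\mathbb Z^3$ together with a strictly positive function $w$ on the subsets of $F$. For a set of edges $T$, write $T_x=(T-x)\cap F$. We give a spanning tree $T$ the weight

$$\prod_x w(T_x). \tag{1}$$

This covers every finite-valued, translation-invariant Hamiltonian of finite range. Infinite-volume limits of these measures are called *Gibbs states* (see section 1.2). Translation-invariant Gibbs states always exist. For example, any subsequential limit of the measures (1) on large tori is one.

Let $\gamma(x)$ be the branch of the vertex nearest to $x\in\mathbb R^3$. We regard it as a compact subset of the sphere $\mathbb R^3\cup\{\infty\}$. Compact sets carry the Hausdorff metric, as in [K].

**Theorem 1.** *Let $T$ be a sample of a translation-invariant Gibbs state of any interaction. Almost surely $T$ is a spanning tree with one end. There is a positive definite matrix $A$, a translation-invariant function of $T$, such that for all $x_1,\dots,x_k\in\mathbb R^3$,*

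$$\big((NA)^{-1}\gamma(NAx_1),\ \dots,\ (NA)^{-1}\gamma(NAx_k)\big)$$

*converges in law as $N\to\infty$. The limit is the scaling limit of the branches of $x_1,\dots,x_k$ in the UST. If the state is ergodic, $A$ is deterministic.*

In particular the limiting branches have dimension $\beta$ at every temperature. Whatever phase transitions the model may have, they affect the limit only through the matrix $A$.

Call an interaction *symmetric* if $F$ and $w$ are invariant under the lattice symmetries that fix the origin.

**Theorem 2.** *For every $F$ there is $\theta(F)>0$ with the following property. Let the interaction be symmetric, with $\max w\le(1+\theta(F))\min w$. Then for every limit of the torus measures, the conclusion of Theorem 1 holds with $A$ the identity.*

These weakly interacting models thus have a non-Gaussian scaling limit with the rotation, dilation and inversion invariance of Kozma's curve.

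### 1.1. Sketch of the proof

Observe the tree through a noisy channel, independently in each window $F+x$. Since $w$ is strictly positive, the channel can be chosen so that the likelihood of the observations cancels the interaction exactly and leaves a product over edges. Given the observations, $T$ is then the uniform spanning tree of a network with conductances bounded above and below. This is chapter 2.

The conductances are correlated, and we know almost nothing about their law. But they are stationary, and this suffices for their random walk to converge to Brownian motion. Mixture representations of this sort have been used for gradient fields [BS], and the arboreal gas has been studied by resampling it as a UST of a random graph [HH].

It remains to find the limit of the tree on such a network. The main difficulty, as in [K], is to show that LERW is *hittable*: a random walk which comes near it must hit it. The proofs in [K, SS] use cut times and the non-intersection exponent, which we do not control on a general network.

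In chapter 3 we argue differently. A random walk erases large loops at almost every scale, while a piece of LERW with small capacity is unlikely to have a large loop attached to it. So few pieces have small capacity. The first assertion rests on a symmetry argument of Lyons, Peres and Schramm [LPS]. Reading capacity off the attached loops is related to the nonpolarity argument in [CLS].

In chapter 4 we pass to the limit, along the lines of [SS, CLS], and identify it by the characterization theorem of [CLS]. Chapter 5 contains examples and the proof of Theorem 2.

### 1.2. About the settings

A boundary condition $\xi$ for a box $Q$ consists of a partition of the boundary vertices of $Q$ and a configuration of edges outside $Q$. Let $Q/\xi$ be the graph obtained by identifying the vertices in each class. The measure $\mu_Q^\xi$ completes the outside configuration by a spanning tree of $Q/\xi$. The tree is chosen with weight (1), the product being over the windows that meet $Q$.

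A *Gibbs state* is a weak limit, as $Q\uparrow\mathbb Z^3$, of mixtures of such measures. This includes free and wired limits. It also includes torus limits, as one sees by conditioning on the edges outside $Q$.

The theorems have two limitations. Hard constraints, where $w$ vanishes, are not covered. Also, we prove convergence of the branches as sets, and not convergence of their lengths.

### 1.3. Preliminaries

A *network* is $\mathbb Z^3$ with conductances $\omega(e)\in[1/\lambda,\lambda]$. We write $S$ for its random walk, $G$ for its Green function and $B(x,r)$ for a Euclidean ball. Constants $C,c$ depend only on $\lambda$ unless stated otherwise.

A network is a Euclidean net in the sense of [K], so Delmotte's theorem [D] gives the following facts (see [K, chapter 2]).

- Gaussian heat kernel bounds and Harnack's inequality hold.
- The expected exit time from a ball of radius $r$, starting at its centre, is of order $r^2$.
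- $G(x,y)\asymp(1+|x-y|)^{-1}$. The same holds for the walk killed on leaving $B(z,r)$, if $x,y\in B(z,4r/5)$.

Let $\operatorname{cap}V$ be the capacity of a finite set $V$. The last exit decomposition gives

$$\mathbb P^x(S\text{ hits }V)\le C\,\frac{\operatorname{cap}V}{d(x,V)},\qquad \operatorname{cap}B(z,r)\le Cr. \tag{2}$$

For $x\in B(z,2r)$ and $V\subset B(z,2r)$ it also gives

$$\mathbb P^x(S\text{ hits }V\text{ before leaving }B(z,4r))\ge c\,\frac{\operatorname{cap}V}{r}. \tag{3}$$

In a finite network, the uniform spanning tree is chosen with weight $\prod_{e\in T}\omega(e)$. The lattice $\mathbb Z^3$ has no non-constant harmonic functions of finite energy, and a bounded change of conductances preserves this. Hence the free and wired limits coincide [BLPS]. We call the common limit $\mathrm{UST}_\omega$. It is generated by Wilson's algorithm rooted at infinity [W, BLPS], and each of its components has one end [LMS].

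### 1.4. Loop erasure

We record the loop erasure of $S[0,t]$ as a list of times $L_t$, starting with $L_0=(0)$.

- If $S_{t+1}\ne S_u$ for all $u\in L_t$, append $t+1$.
- If $S_{t+1}=S_u$ with $u\in L_t$, delete all entries after $u$. In this case we say that the walk *closes the loop* $S[u,t+1]$ at time $t+1$.

Stop the walk on leaving a finite set $D$, or run it forever if $D=\mathbb Z^3$. Let $u_0<u_1<\dots$ be the final list. The LERW is $\eta_i=S_{u_i}$, and $S[u_i,u_{i+1}-1]$ is the *excursion* attached to $\eta_i$. Every closed loop is contained in one excursion.

Let $m$ be the random walk loop measure. We use the following standard facts [LL, chapter 9].

The Green function of the walk killed outside $V$ satisfies
$$G_V(x,x)=\exp m(\text{loops in }V\text{ through }x).$$

Given $\eta$, the excursions are independent. The $i$-th is a closed walk in $D\setminus\eta[0,i)$, with probability proportional to the product of its transition probabilities. Hence, for any set of indices $I$ and radii $r_i$,

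$$\mathbb P\big(\text{the $i$-th excursion stays in }B(\eta_i,r_i)\text{ for all }i\in I\mid\eta\big)\ \ge\ e^{-m(\mathcal L)}, \tag{4}$$

where $\mathcal L$ is the set of loops that, for some $i\in I$, pass through $\eta_i$ and leave $B(\eta_i,r_i)$.

For finite $D$, the probability that $\eta$ equals a given path is the product of its transition probabilities times $\exp m(\text{loops in $D$ that meet it})$. Apply this in $D$ and in $D\setminus V$, and sum over paths. This gives

$$\mathbb E\big[\mathbf 1_{\{\eta\cap V=\emptyset\}}e^{-m_D(\eta,V)}\big]=\mathbb P(S\text{ leaves }D\text{ before hitting }V), \tag{5}$$

where $m_D(\eta,V)$ is the mass of the loops in $D$ that meet both sets.

## 2. Interactions as random conductances

**Theorem 3.** *Let $T$ be a sample of a translation-invariant Gibbs state. One can construct random conductances $\omega$, as a translation-equivariant function of $T$ and an independent i.i.d. field, such that:*

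1. *$\omega(e)\in[1/\lambda,\lambda]$, where $\lambda$ depends only on the interaction;*
2. *given $\omega$, the law of $T$ is $\mathrm{UST}_\omega$.*

For $b\in(0,1)$ and $\sigma,t\subset F$, put $\varphi_\sigma(t)=b^{|t\triangle\sigma|}$.

**Lemma 2.1.** *If $b$ is small enough, then $w=\sum_{\sigma\subset F}a_\sigma\varphi_\sigma$ with all $a_\sigma>0$. If $1\le w\le2$, then $b$ may be chosen to depend only on $|F|$, and $a_\sigma\le3$.*

*Proof.* The matrix $(\varphi_\sigma(t))_{\sigma,t}$ tends to the identity as $b\to0$. So it is invertible for small $b$, and the coefficient $a_\sigma$ tends to $w(\sigma)$. The convergence is uniform over bounded $w$. ∎

Each $\varphi_\sigma$ is a product over edges:

$$\varphi_\sigma(t)=b^{|\sigma|}\prod_{e\in t}b_\sigma(e),\qquad b_\sigma(e)=\begin{cases}1/b&e\in\sigma,\\ b&e\notin\sigma.\end{cases} \tag{6}$$

*Proof of Theorem 3.* Given $T$, choose spins $\sigma_x\subset F$ independently, with

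$$\mathbb P(\sigma_x=\sigma\mid T)=\frac{a_\sigma\varphi_\sigma(T_x)}{w(T_x)}. \tag{7}$$

Define

$$\omega(e)=\prod_{x:\ e-x\in F}b_{\sigma_x}(e-x).$$

The product has at most $|F|$ factors, so clause 1 holds with $\lambda=b^{-|F|}$.

Suppose first that $T$ has law $\mu_Q^\xi$. The denominators in (7) cancel the weight (1). By (6), given the spins, $T\cap Q$ is therefore the uniform spanning tree of $Q/\xi$ with conductances $\omega$.

Let $f$ be an increasing function of the edges of a box $Q_0$ in the interior of $Q$. Let $W_{Q_0,\omega}(f)$ and $F_{Q_0,\omega}(f)$ be its expectations for the wired and free trees of $Q_0$. By stochastic monotonicity under contraction and deletion [FM, BLPS],

$$W_{Q_0,\omega}(f)\le\mathbb E[f(T)\mid(\sigma_x)]\le F_{Q_0,\omega}(f).$$

Thus, for any $g\ge0$ that depends on finitely many spins,

$$\mathbb E[g\,W_{Q_0,\omega}(f)]\le\mathbb E[g\,f(T)]\le\mathbb E[g\,F_{Q_0,\omega}(f)].$$

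By (7), all three terms are expectations of fixed local functions of $T$. So the inequalities pass to mixtures and weak limits, and hold in the Gibbs state.

Now let $Q_0\uparrow\mathbb Z^3$. For every $\omega$, both $W_{Q_0,\omega}(f)$ and $F_{Q_0,\omega}(f)$ tend to the $\mathrm{UST}_\omega$ expectation of $f$. Increasing local functions determine a law, so clause 2 follows. ∎

*Remark.* The proof uses nothing special to dimension three. In the plane it brings interacting trees into the setting of [YY]. We do not work out the consequences here.

## 3. Hittability

Throughout this chapter the network is arbitrary.

**Theorem 4.** *For every $K$ there are $a>0$ and $C$, depending on $K$ and $\lambda$, such that the following holds. Let $\eta$ be a LERW in any $D$, from any starting point, and let $z\in\mathbb Z^3$ and $C\le s\le r$. With probability at least $1-C(s/r)^K$, if $\eta$ meets both $B(z,s)$ and the complement of $B(z,r)$, then*

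$$\mathbb P^x\big(S'\text{ leaves }B(z,r)\text{ before hitting }\eta\big)\le C(s/r)^a\qquad\text{for all }x\in B(z,s).$$

*Here $S'$ is an independent walk.*

### 3.1. Closing loops

**Lemma 3.1.** *There is $c_1>0$ such that the following holds for $r\ge C$. Condition on $S[0,t]$ and let $x=S_t$. With probability at least $c_1$, the walk closes a loop of diameter at least $r/2$ after time $t$ and before leaving $B(x,2r)$.*

*Proof.* Let $\tau$ be the first time after $t$ that $S$ leaves $B(x,r)$. Let $\tau_0$ be the last time before $\tau$ that $S$ is in $B(x,r/2)$. Put

$$\Gamma=\{S_u:u\in L_\tau,\ u\le\tau_0\}\cap B(x,r+1).$$

Suppose $S$ visits $\Gamma$ after time $\tau$, at the vertex with entry $u$. Either it closes a loop starting at $u$, or the entry $u$ has already been deleted, after time $\tau$, by a loop that starts even earlier. In both cases the loop contains $S_{\tau_0}$ and $S_\tau$, so its diameter is at least $r/2$.

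After time $\tau$ the walk must cross the sphere of radius $3r/2$. The probability of hitting $\Gamma$ before leaving $B(x,2r)$ is harmonic between the radii $r+1$ and $2r$. By Harnack's inequality it is therefore enough to prove

$$\mathbb P(Y\text{ hits }\Gamma)\ge c, \tag{8}$$

where $Y$ is an independent walk from a fixed point on that sphere, killed on leaving $B(x,2r)$.

Let $J$ be the number of pairs $(i,j)$ with $t\le i<\tau$ and $S_i=Y_j\in B(x,r/2)$. The Green function estimates give $\mathbb EJ\ge cr$ and

$$\mathbb EJ^2\le\frac Cr\sum_{y,y'\in B(x,r/2)}\frac1{(1+|y-x|)(1+|y-y'|)^2}\le Cr^2.$$

Fix such a pair and condition on $S[0,i]$ and $Y[0,j]$. Continue each walk until it leaves $B(x,r)$. The two continuations are independent and identically distributed, and both start at the tip of the loop erasure $\ell$ of $S[0,i]$.

For each continuation, note the earliest vertex of $\ell$ that it visits. Call the pair *good* if the vertex noted for $Y$ comes no later on $\ell$ than the vertex noted for $S$. By symmetry this has conditional probability at least $1/2$.

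For a good pair, the vertex noted for $Y$ is not erased before time $\tau$. Its entry is at most $i\le\tau_0$, so it belongs to $\Gamma$.

The number of good pairs has mean at least $\mathbb EJ/2$ and second moment at most $\mathbb EJ^2$. So it is positive with probability at least $c$, which proves (8). ∎

### 3.2. Loops that meet a small set

**Lemma 3.2.** *If $r\ge C$ and $\operatorname{cap}V\le cr$, then the loops of diameter at least $r$ that meet $V$ have mass at most*
$$C\Big(1+\frac{\operatorname{diam}V}{r}\Big)^3\,\frac{\operatorname{cap}V}{r}.$$

*Proof.* By covering $V$ with balls, we may assume that $V\subset B(y,r/10)$. The loops in question then leave $B(y,r/3)$.

For $x,x'$ on the outer boundary of $B(y,r/3)$, let $H(x,x')$ be the probability that the walk from $x$ hits $V$ and then first leaves the ball at $x'$. Cut each loop at these exits. This shows that the mass of the loops that meet $V$ and leave the ball is
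$$\sum_{n\ge1}\frac1n\operatorname{Tr}H^n.$$

By (2) and Harnack's inequality, $H(x,x')\le C(\operatorname{cap}V/r)\,\pi(x')$, where $\pi$ is the exit distribution from $y$. Hence $\operatorname{Tr}H^n\le(C\operatorname{cap}V/r)^n$, and the lemma follows. ∎

### 3.3. Proof of Theorem 4

Put $\rho_j=8^js$ for $1\le j\le M$, where $M=\lfloor\log_8(r/s)\rfloor-1$. We may assume that $M$ is large. We shall choose a large constant $n$ and then a small constant $\kappa$. Put $r_j=\rho_j/n$.

We first show that the random walk closes large loops at most scales. A *trial at scale $j$* begins when $S$ visits the shell
$$\{y:\ 3\rho_j/2\le|y-z|<3\rho_j/2+1\},$$
provided no trial is in progress. It ends when $S$ has moved a distance $\rho_j/4$. Call the trial *quiet* if no loop of diameter greater than $2r_j$ is closed during it.

**Lemma 3.3.** *Let $q=(1-c_1)^{cn}$. The probability that there are at least $k$ quiet trials is at most $C\,8^{M/2}(Cq)^k$.*

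*Proof.* Apply Lemma 3.1 repeatedly with $r=5r_j$. A trial contains at least $cn$ complete applications. So, whatever the past, it is quiet with probability at most $q$.

Each trial at scale $j$ spends an expected time at least $c\rho_j^2$ in $B(z,2\rho_j)$. Starting from $x$, the expected total time in that ball is at most $C\rho_j^2\min(1,\rho_j/|x-z|)$. Hence the expected number of quiet trials at scale $j$ is at most $Cq\min(1,\rho_j/|x-z|)$.

Let $g(x)=(s+|x-z|)^{-1/2}$. Start at $x$ with no trial in progress, and let $X$ be the endpoint of the next quiet trial. Then

$$\mathbb E[g(X);\ X\text{ exists}]\le Cq\sum_j\min\Big(1,\frac{\rho_j}{|x-z|}\Big)\rho_j^{-1/2}\le Cq\,g(x).$$

Iterate this $k$ times. At the start $g\le s^{-1/2}$, and at the end of any trial $g\ge c\,8^{-M/2}s^{-1/2}$. The lemma follows. ∎

Now suppose that $\eta$ meets $B(z,s)$ and leaves $B(z,r)$. For each $j$ choose, by a deterministic rule, a subpath $\pi_j$ of $\eta$ that crosses the annulus $\{\rho_j\le|y-z|\le2\rho_j\}$ and stays inside it. Call $j$ *thin* if $\operatorname{cap}\pi_j\le\kappa\rho_j$. Let $\mathcal T$ be the event that at least $M/2$ scales are thin.

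Condition on $\eta$. By (4) and Lemma 3.2, the probability that for every thin $j$, every excursion attached to $\pi_j$ stays within $r_j$ of its root, is at least $\exp(-Cn^4\kappa M)$. We take $\kappa$ so small that this is at least $e^{-M}$.

When this happens, consider the stretch of $S$ made of $\pi_j$ and its excursions, for a thin $j$. It crosses the annulus and closes no loop of diameter greater than $2r_j$. It begins and ends at distance at least $\rho_j/2-2$ from the middle shell, so it contains a complete trial at scale $j$. That trial is quiet. By Lemma 3.3,

$$e^{-M}\,\mathbb P(\mathcal T)\le C\,8^{M/2}(Cq)^{M/2}.$$

For $n$ large enough, this gives $\mathbb P(\mathcal T)\le C8^{-KM}\le C(s/r)^K$.

Finally, suppose $\mathcal T$ fails, and start $S'$ in $B(z,s)$. If $j$ is not thin, then by (3), between leaving $B(z,\rho_j/2)$ and leaving $B(z,4\rho_j)$ the walk hits $\pi_j$ with probability at least $c\kappa$. These time intervals are disjoint. So $S'$ leaves $B(z,r)$ without hitting $\eta$ with probability at most $(1-c\kappa)^{M/2}$. ∎

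**Corollary.** *There is $a>0$ such that, for fixed $R$, small $\delta$ and all large $N$, the following holds with probability at least $1-C(R)\delta$. If $\eta$ has diameter at least $10\sqrt\delta N$, then from every $x\in B(0,RN)$ with $d(x,\eta)\le\delta N$, an independent walk hits $\eta$ before moving a distance $2\sqrt\delta N$, except with probability $C\delta^a$.*

*Proof.* Apply Theorem 4 with $K=8$, $s=2\delta N$ and $r=\sqrt\delta N$, at each of the $C(R)\delta^{-3}$ points of a $\delta N$-net. ∎

Letting $r\to\infty$ in Theorem 4 shows that an independent walk almost surely hits the infinite LERW. By Wilson's algorithm, $\mathrm{UST}_\omega$ is therefore connected.

## 4. The limit process

Let $p_t(x,y)$ be the transition kernel of the continuous-time walk that crosses each edge $e$ at rate $\omega(e)$. Its jump chain is $S$. We say that the network *homogenizes*, with positive definite matrix $A$, if

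$$N^3\det A\cdot p_{N^2t}(NAx,NAy)\longrightarrow(2\pi t)^{-3/2}e^{-|x-y|^2/2t} \tag{9}$$

locally uniformly in $t>0$ and $x,y\in\mathbb R^3$. Here points are rounded to the lattice.

Stationary ergodic conductances in $[1/\lambda,\lambda]$ homogenize almost surely, with a deterministic $A$. This is the classical homogenization theorem [Ku, Ko]. It gives convergence of the semigroups in $L^2$, and the Hölder continuity that follows from the parabolic Harnack inequality [D] upgrades this to (9).

**Theorem 5.** *Suppose $\omega$ homogenizes with matrix $A$, and let $T$ have law $\mathrm{UST}_\omega$. Then the rescaled branches in Theorem 1 converge jointly in law, and the limit does not depend on $\omega$.*

*Proof of Theorem 1, given Theorem 5.* Use the conductances of Theorem 3. They are stationary, so by ergodic decomposition they homogenize almost surely, with a translation-invariant matrix $A$.

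Adjoining an independent i.i.d. field does not enlarge the invariant $\sigma$-field. So $A$ is a function of $T$, and it is constant if $T$ is ergodic.

Given $\omega$, the configuration $T$ is $\mathrm{UST}_\omega$, hence a one-ended tree. Apply Theorem 5 to $\omega$ and to the constant network, for which $A$ is a scalar. Then integrate over $\omega$. ∎

For the rest of the chapter we apply the map $(NA)^{-1}$ to space and divide time by $N^2$. Constants may now depend on $A$. By (9) and the Gaussian bounds, the walk and its bridges converge to Brownian motion $W$ and its bridges, from any convergent sequence of starting points.

### 4.1. One branch in a bounded domain

For compact $K,V\subset\overline D$, let $m_D(K,V)$ be the mass, under the Brownian loop measure, of the loops in $D$ that meet both sets. Put

$$\Psi(K,V)=\mathbf 1_{\{K\cap V=\emptyset\}}\,e^{-m_D(K,V)}.$$

**Theorem (Cai, Li and Shiraishi [CLS, Theorems 1.1 and 1.2]).** *Let $D\subset\mathbb R^3$ be a bounded connected Lipschitz domain and let $x\in D$. Consider laws on the compact connected sets $K\subset\overline D$ that contain $x$ and meet $\partial D$ in a single point. Exactly one such law, $\nu_{D,x}$, satisfies*

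$$\mathbb E\,\Psi(K,V)=\mathbb P^x(W\text{ leaves }D\text{ before hitting }V)\quad\text{for all compact }V\subset D. \tag{10}$$

*It is the scaling limit of LERW on $\mathbb Z^3$.*

**Lemma 4.1.** *Let $\eta_N$ be the LERW of the rescaled network, started at $x_N\to x$ and stopped on leaving $D$. Then the law of $\eta_N$ converges to $\nu_{D,x}$.*

*Proof.* Pass to a subsequence and a coupling in which $\eta_N\to K$ almost surely, and the stopped walk converges to the stopped Brownian motion. Then $K$ is connected and contains both $x$ and the Brownian exit point. It lies in the Brownian path, so it has no other point on $\partial D$. It remains to verify (10).

*Step 1: the loop measures.* Apart from loops that do not move, the loop measure $m_N$ of the rescaled network is obtained from

$$\sum_y\int_0^\infty p_t(y,y)\,\mathbb P^t_{y,y}\,\frac{dt}t$$

by forgetting the root and the holding times [LJ]. Here $\mathbb P^t_{y,y}$ is the law of the bridge.

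Restricted to roots in a bounded set and to durations in $[t_0,t_1]$, this measure converges weakly to the corresponding Brownian one, by (9). Fix $r>0$. By the heat kernel bounds, the loops in $D$ with diameter at least $r$ and duration outside $[t_0,t_1]$ have mass tending to zero as $t_0\to0$ and $t_1\to\infty$, uniformly in large $N$.

*Step 2: near misses.* Consider the loops in $D$ with duration in $[t_0,t_1]$ that come within $\delta$ of $\eta_N$ but do not meet it. We claim that their mass tends to zero in probability, as $N\to\infty$ and then $\delta\to0$.

By reversibility we may assume that the bridge, of duration $t$, first comes within $\delta$ of $\eta_N$ before time $t/2$. Up to time $3t/4$ its law has density at most $C(t_0)$ with respect to the free walk.

After the first approach, the free walk moves a distance $C\sqrt\delta$ within time $t/4$, with probability tending to one. By the corollary to Theorem 4, it hits $\eta_N$ before moving that far, except with probability $C\delta^a$. This proves the claim.

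*Step 3: the limit of (5).* Let $V^r$ be the closed $r$-neighbourhood of $V$, with $r$ so small that $V^{3r}\subset D$. Let $\Psi_N$ be the discrete analogue of $\Psi$. We claim that, in probability,

$$\Psi(K,V^{3r})-o(1)\le\Psi_N(\eta_N,V^{2r})\le\Psi(K,V^r)+o(1). \tag{11}$$

For the lower bound we may assume $K\cap V^{3r}=\emptyset$. For small $\delta$ and large $N$, the path $\eta_N$ lies in $K^\delta$ and avoids $V^{2r}$. Meeting both $K^\delta$ and $V^{2r}$ is a closed condition on a loop, and forces its diameter to be at least $r/2$. Brownian loops in $\overline D$ that touch $\partial D$ have mass zero.

So by Step 1, the upper limit of the discrete mass is at most $m_D(K^\delta,V^{2r})$. As $\delta\to0$ this decreases to $m_D(K,V^{2r})\le m_D(K,V^{3r})$.

For the upper bound, if $K$ meets $V^r$ then $\eta_N$ eventually meets $V^{2r}$, and both sides vanish. Otherwise, consider the loops in $D$ with duration in $(t_0,t_1)$ that meet the interiors of both $K^{\delta/2}$ and $V^{2r}$. This is an open set of loops. By Step 1, the lower limit of its discrete mass is at least the Brownian mass of the loops of such durations that meet $K$ and $V^r$.

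For large $N$ these discrete loops come within $\delta$ of $\eta_N$. By Step 2, all but a vanishing mass of them meet $\eta_N$. Let $\delta\to0$, and then $t_0\to0$ and $t_1\to\infty$. This proves (11).

Write $P(V)$ for the right side of (10). Take expectations in (11) and use (5) together with the convergence of the walk. We get

$$\mathbb E\,\Psi(K,V^{3r})\le P(V^r),\qquad P(V^{3r})\le\mathbb E\,\Psi(K,V^r).$$

As $r\downarrow0$ we have $\Psi(K,V^r)\uparrow\Psi(K,V)$ and $P(V^r)\uparrow P(V)$. This gives (10). ∎

### 4.2. Proof of Theorem 5

In this section distances are measured on the sphere $\mathbb R^3\cup\{\infty\}$.

Generate the branches $\gamma_1^N,\dots,\gamma_k^N$ by Wilson's algorithm. Let $T_0^N=\{\infty\}$. Let $\pi_i^N$ be the loop erasure of a walk from $x_i$ stopped on $T_{i-1}^N$, and put $T_i^N=T_{i-1}^N\cup\pi_i^N$. Thus $T_i^N$ is the union of the first $i$ branches.

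**Lemma 4.2.** *For every $\epsilon>0$ there is $\delta>0$ such that, for all large $N$ and all $i\le k$, the following holds with probability at least $1-\epsilon$. From any vertex within $\delta$ of $T_i^N$, an independent walk stopped on $T_i^N$ has a range of diameter at most $\epsilon$, except with probability $\epsilon$.*

*Proof.* For vertices near $\infty$ this follows from (2). Any other such vertex lies in a fixed bounded set and is close to one of the branches. Each branch is an infinite LERW, so the corollary to Theorem 4 applies. ∎

Pass to a subsequence along which all the sets $\pi_i^N,\gamma_i^N,T_i^N$ converge jointly in law, and couple them so that they converge almost surely. Call the limits $\pi_i,\gamma_i,T_i$.

*The law of $(\pi_1,\dots,\pi_k)$.* We show by induction on $i$ that the law of $(\pi_1,\dots,\pi_i)$ depends neither on the network nor on the subsequence. Condition on the first $i-1$ paths for all $N$, and run the next walk independently.

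Given $\epsilon$, let $\delta'$ be supplied by Lemma 4.2. Then choose $\delta<\delta'/8$ so that the lemma also holds with $2\delta$ and $\min(\epsilon,\delta'/4)$ in place of $\delta$ and $\epsilon$.

If $d(x_i,T_{i-1})<\delta$, then with high probability $\pi_i^N$ has diameter at most $\epsilon$.

Otherwise, choose a smooth open set that contains $\{y:d(y,T_{i-1})\ge\delta\}$ and whose closure misses $T_{i-1}$. We can choose it from a fixed countable family, by a rule that depends only on $T_{i-1}$ and $\delta$. Let $D$ be its component containing $x_i$.

Let $\tau'$ be the first time the walk comes within $\delta'$ of $T_{i-1}^N$, and let $\tau$ be its exit time from $D$. For large $N$ we have $\tau'\le\tau$, the walk has not hit $T_{i-1}^N$ by time $\tau$, and at time $\tau$ it is within $2\delta$ of $T_{i-1}^N$. With probability at least $1-4\epsilon$, both of the following hold:

- the range of the walk after $\tau'$ has diameter at most $\epsilon$;
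- the range after $\tau$ stays within $\delta'/2$ of $T_{i-1}^N$, and so misses the range before $\tau'$.

In that case $\pi_i^N$ and the loop erasure at time $\tau$ have the same entries before $\tau'$. All their other vertices lie in a set of diameter at most $\epsilon$. So the two paths are within Hausdorff distance $\epsilon$.

By Lemma 4.1, the second path converges in law to $\nu_{D,x_i}$. Hence, up to an error that vanishes with $\epsilon$, the conditional law of $\pi_i$ is a fixed function of $T_{i-1}$. When comparing two networks we take $\delta$ small enough for both. This completes the induction.

*Recovering the branches.* The case $i=1$, applied to each starting point, shows that every $\gamma_i$ has the law of the scaling limit of the infinite LERW on $\mathbb Z^3$. So $\gamma_i$ is a simple arc from $x_i$ to $\infty$ [SS, LS]. The set $\pi_i$ is a connected subset of this arc and contains $x_i$, so it is an initial subarc.

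With high probability, all points of $\pi_i^N$ within $\delta'$ of $T_{i-1}^N$ lie in a set of diameter at most $\epsilon$. Therefore $\pi_i$ meets $T_{i-1}$ in exactly one point.

It follows that $T_k$ is a topological tree, and $\gamma_i$ is the unique arc in it from $x_i$ to $\infty$. So $(\gamma_1,\dots,\gamma_k)$ is a function of $(\pi_1,\dots,\pi_k)$, and its law too depends neither on the network nor on the subsequence. By compactness, the full sequence converges. ∎

## 5. Examples

Take $F$ to be the six edges at the origin. Theorem 1 then applies to each of the following weights, for every $u\in(0,\infty)$:

- $u^{\#\{\text{leaves}\}}$;
- $u^{\#\{\text{pairs of adjacent perpendicular edges}\}}$, a tree with bending energy;
- $u^{\#\{\text{vertices of degree at least }3\}}$.

For small $u$ the last two trees consist mostly of long straight or unbranched pieces, and locally look nothing like the UST. Their scaling limit is nevertheless a linear image of it. All three interactions are symmetric, so Theorem 2 applies when $u$ is near 1.

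### 5.1. Invariance

*Proof of Theorem 2.* Normalize so that $1\le w\le1+\theta$. Write $w=(1-\theta)+\theta v$ with $1\le v\le2$, and apply Lemma 2.1 to $v$. This represents $w$ using one additional spin value $*$, for which

$$\varphi_*\equiv1,\qquad b_*\equiv1,\qquad a_*=1-\theta.$$

All the other coefficients lie in $(0,3\theta]$, and $b$ depends only on $|F|$. Theorem 3 holds for this representation, with the same proof.

The representation respects the lattice symmetries, so the law of $\omega$ is invariant under them. We shall show that the spins are ergodic. Then $A$ is deterministic and commutes with the symmetries of the cube. So it is a scalar, which can be absorbed into $N$.

Work on a torus with $n$ sites. Let $\mathbb E_\omega$ denote expectation for the uniform spanning tree with the conductances of the current spin configuration. Given the other spins, the probability that the spin at $x$ equals $\sigma$ is proportional to

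$$a_\sigma\,\mathbb E_\omega\big[\varphi_\sigma(T_x)/\varphi_{\sigma_x}(T_x)\big].$$

The ratio inside the expectation lies between $b^{|F|}$ and $b^{-|F|}$.

Now change the spin at a site $y\ne x$. The conditional law at $x$ changes, in total variation, by at most $C(F)\theta\,\Delta_x$. Here $\Delta_x$ is the total variation distance between the old and new laws of $T_x$.

Changing one conductance $\omega(e)$ changes only the probability that $e\in T$, and not the two conditional laws given $e\in T$ and given $e\notin T$. By [FM], on the other edges the second law dominates the first. Since all spanning trees have the same size, the two can be coupled to differ in $e$ and exactly one more edge.

The spin at $y$ affects $|F|$ conductances. So the old and new trees can be coupled to differ in at most $2|F|$ edges. Each edge lies in at most $|F|$ windows, and therefore

$$\sum_x\Delta_x\le2|F|^2.$$

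For small $\theta$, the total influence of $y$ on the other spins is thus at most $1/2$. By path coupling, a step of the heat-bath dynamics for the spins contracts the expected Hamming distance by the factor $1-1/(2n)$. Its spectral gap is therefore at least $1/(2n)$ [LP, Theorem 13.1].

The resulting Poincaré inequality shows that, for any local function $g$ of the spins and any box $Q$, the sum of the translates of $g$ over $Q$ has variance at most $C(g)|Q|$, uniformly in $n$. This bound passes to the limit. Hence the spatial averages of $g$ converge to a constant, and the spins are ergodic. ∎
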